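\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cB{\mathcal{B}}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Periodic Orbits on Integral Manifolds]{Periodic Orbits on the Integral Manifolds of the Planar Three-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any three positive masses, any negative energy and any nonzero angular momentum, we show that every connected component of the integral manifold of the planar three-body problem contains a collision-free relative periodic orbit. The main step extends Birkhoff's theorem on retrograde orbits from the restricted problem to the full problem. It rests on following the sign of the momentum conjugate to longitude on the shape sphere. For eleven or more bodies with arbitrary masses, we find infinitely many collision-free relative periodic orbits at every negative energy and every angular momentum, zero included.
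\end{abstract}

\maketitle

\section{Introduction and History}

The energy $h$ and the angular momentum $c$ divide the phase space of the planar three-body problem into invariant sets $\cM(h,c)$, the integral manifolds. A solution is \emph{relative periodic} if it repeats itself up to a rotation. There are no such solutions when $h\ge0$, because the moment of inertia is then a strictly convex function of time. Does every integral manifold of negative energy carry one? These manifolds are noncompact even after collisions are regularized, so the general existence theorems for compact energy levels do not apply. To our knowledge the question has remained open.

We answer it for $c\neq0$. For all masses and all $h<0$, every connected component of $\cM(h,c)$ contains a collision-free relative periodic solution (theorem~\ref{th_components}). Euler's homographic solutions take care of the components whose Hill region contains a collinear central configuration. In each of the other components two of the bodies form a permanent binary, and there we find an orbit on which the binary turns against the total angular momentum (theorem~\ref{th_retrograde}). For $N\ge11$ bodies with arbitrary masses we obtain infinitely many relative periodic solutions for every $h<0$ and every $c$ (theorem~\ref{th_N}). For $4\le N\le10$, and for three bodies with $c=0$, our results need an inequality among the masses.

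The topology of the integral manifolds was worked out by Smale \cite{Smale} and Easton \cite{Easton}. It depends on $h$ and $c$ only through $hc^2$. When $|h|c^2$ exceeds the values given by Euler's three configurations there are three components, one for each binary. This is the phenomenon of Hill stability \cite{MarchalBozis}. Moeckel \cite{Moeckel} describes it by means of Hill regions on the shape sphere, as we do below.

Birkhoff \cite{Birkhoff} treated the corresponding question for the circular restricted problem. For every mass ratio and every energy below the first critical value, he found a symmetric retrograde orbit around each primary; see \cite[section 5]{LiuSalomao} for a recent account. His shooting argument uses the monotonicity of a combination of velocity and position in the rotating frame. We borrow this idea. In the full problem the part of his quantity is played by one of Lagrange's rotation-invariant variables, and the configurations where its derivative vanishes are the balanced configurations of Albouy and Chenciner \cite{AlbouyChenciner}.

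For three positive masses, perturbation theory gives relative periodic orbits when the binary is very tight \cite{Moulton} or one mass is very small \cite{Hadjidemetriou}. For fixed masses the first of these results covers only sufficiently large values of $|h|c^2$. Broucke \cite{Broucke} and H\'enon \cite{Henon} followed retrograde families numerically far beyond that range.

Variational methods need no small parameter. They have produced retrograde orbits for large sets of masses, notably in the work of Arioli, Gazzola and Terracini \cite{AGT} and of Chen \cite{Chen}. However, they prescribe the period and the rotation angle, and do not control $hc^2$. This drawback is pointed out by Hu, Liu, Ou and Yu \cite{HLOY}. They, and also Sakaguchi and Shibayama \cite{SakaguchiShibayama}, prescribe both integrals in the spatial isosceles problem, which requires two equal masses and reduces to two degrees of freedom. The reduced planar problem has three.

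We start from the reduced equations on the shape sphere and single out a class of half-orbits by two strict inequalities. Section~\ref{sec_arcs} shows that these inequalities cannot degenerate as long as the binary is permanent. Section~\ref{sec_compact} uses regularization to show that the half-orbits can leave every compact set only by becoming a pair of widely separated circles. A degree computation near that limit then gives the theorems for three bodies. In the last section we add bodies by repeatedly replacing one of them with a tight binary. This is a familiar device, used for example by Meyer \cite{Meyer}, Kudryavtseva \cite{Kudryavtseva} and Fontaine and Garc\'ia-Azpeitia \cite{FGA}. Applied to an orbit of zero angular momentum, it reaches all values of $hc^2$ at once.

\section{The Shape Sphere and Hill's Regions}

\subsection{The reduced equations}
Identify the plane with $\C$, and write $a\cdot b=\re(\bar ab)$ and $a\wedge b=\im(\bar ab)$. The center of mass is fixed at the origin. The gravitational constant and the total mass are taken to be $1$. Set
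$$
m=m_1+m_2,\quad \kappa=m_3=1-m,\quad \alpha=\frac{m_1}{m},\quad \beta=\frac{m_2}{m},\quad \mu=\alpha\beta m,\quad \nu=\kappa m .
$$
The Jacobi vectors $z=q_2-q_1$ and $Z=q_3-\alpha q_1-\beta q_2$ have lengths $r$ and $R$. With $f(Y)=Y/|Y|^3$, Newton's equations are
\begin{equation}\label{eq_newton}
\begin{aligned}
\ddot z&=-mf(z)+\kappa\bigl(f(Z-\alpha z)-f(Z+\beta z)\bigr),\\
\ddot Z&=-\alpha f(Z+\beta z)-\beta f(Z-\alpha z).
\end{aligned}
\end{equation}
The energy is $h=K-U$, where $2K=\mu|\dot z|^2+\nu|\dot Z|^2$ and $U=\sum m_im_j/r_{ij}$. The moment of inertia and the angular momentum are
$$
I=\mu r^2+\nu R^2=\sum m_im_jr_{ij}^2,\qquad c=\nu L-\mu\ell,
$$
where $L=Z\wedge\dot Z$ and $\ell=-z\wedge\dot z$. Thus $\ell>0$ when the binary turns clockwise.

The shape of the triangle is described by $\zeta=x+iy=\bar zZ/R^2$. We use the abbreviations
$$
s=|\zeta|=\frac rR,\qquad \sigma=\frac{s}{m^{1/3}},\qquad g=\frac\mu\nu,\qquad Q=gm^{2/3},\qquad w=gs^2=Q\sigma^2 .
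$$
Longitude $\chi$ and latitude $\lambda$ on the shape sphere are defined by
\begin{equation}\label{eq_sphere}
(\cos\lambda\cos\chi,\ \cos\lambda\sin\chi,\ \sin\lambda)=\frac{(1-w,\ -2\sqrt g\,x,\ 2\sqrt g\,y)}{1+w}.
\end{equation}
The collinear shapes form the equator. The binary collision shapes $b_{ij}$ lie on it, at longitudes $-\pi<\chi_{23}<\chi_{12}=0<\chi_{13}<\pi$, and
\begin{equation}\label{eq_distances}
r_{ij}^2=\frac{I}{2\mu_{ij}}\bigl(1-\cos\lambda\cos(\chi-\chi_{ij})\bigr),\qquad \mu_{ij}=\frac{m_im_j}{m_i+m_j}.
\end{equation}
The function $V=\sqrt I\,U$ depends only on the shape. For the reduction to size and shape variables, see \cite{Moeckel,MoeckelMontgomery}.

The quantity whose sign we will follow is
$$
D=\sqrt{\mu\nu}\,(z\cdot\dot Z-Z\cdot\dot z).
$$
Put $\eta_\pm=(\sqrt\nu Z\mp i\sqrt\mu z)/\sqrt2$. Then $2K=|\dot\eta_+|^2+|\dot\eta_-|^2$ and
$$
2|\eta_\pm|^2=I(1\mp\sin\lambda),\qquad \chi=\arg\eta_+-\arg\eta_-,\qquad 2\,\eta_\pm\wedge\dot\eta_\pm=c\pm D .
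$$
In particular $D=-c$ over the north pole. Away from the poles, polar coordinates for $\eta_\pm$ give
\begin{equation}\label{eq_kinetic}
2K=\frac{\dot I^2}{4I}+\frac{c^2}{I}+\frac I4\bigl(\dot\lambda^2+\dot\chi^2\cos^2\lambda\bigr)
\end{equation}
and the equations of motion
\begin{align}
I\dot\chi\cos^2\lambda&=2(D+c\sin\lambda),\label{eq_chi}\\
\dot D&=2U_\chi,\label{eq_D}\\
\tfrac{d}{dt}(I\dot\lambda)&=-\dot\chi\cos\lambda\,(2c+I\dot\chi\sin\lambda)+4U_\lambda.\label{eq_lambda}
\end{align}

\begin{remark}
If $\Omega=L/R^2$ is the angular velocity of $Z$, then $D=-\sqrt{\mu\nu}\,R^2(\dot x+2\Omega y)$. For $R=\Omega=1$ the last factor is Birkhoff's quantity.
\end{remark}

\subsection{Hill's regions}\label{sec_hill}
Suppose $h<0$ and $c>0$, and introduce the scale-invariant parameter
$$v=c\sqrt{2|h|}.$$
Since $2KI=2hI+2V\sqrt I\le V^2/(2|h|)$, formula (\ref{eq_kinetic}) gives
\begin{equation}\label{eq_speed}
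\Bigl(\frac{I}{2c}\Bigr)^2\bigl(\dot\lambda^2+\dot\chi^2\cos^2\lambda\bigr)\le\frac{V^2}{v^2}-1 .
\end{equation}
So the shape stays in the \emph{Hill region} $\{V\ge v\}$.

By (\ref{eq_distances}), $V$ is a strictly convex function of $\chi$ on each arc of the equator between two collisions. Its minimum on such an arc is an Euler shape. Let $\chi_-\in(\chi_{23},0)$ and $\chi_+\in(0,\chi_{13})$ be the longitudes of the two Euler shapes adjacent to $b_{12}$, and let $v_*$ be the larger of their values of $V$. On the equator,
\begin{equation}\label{eq_signs}
V_\chi>0\quad\text{for }\chi_-<\chi<0,\qquad\qquad V_\chi<0\quad\text{for }0<\chi<\chi_+ .
\end{equation}

States with $D\ge0$ and $\lambda\ge0$ are confined more closely. They do not lie over the pole, and (\ref{eq_chi}) and (\ref{eq_speed}) imply
\begin{equation}\label{eq_improved}
V\cos\lambda\ge v .
\end{equation}
By (\ref{eq_distances}), each of the three terms of $V\cos\lambda$ increases as one descends a meridian to the equator. Hence $V\cos\lambda\le v_*$ on the meridians $\chi=\chi_\pm$. For $v>v_*$ it follows that
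$$
\cR_v=\{0\le\lambda<\pi/2,\ \ \chi_-<\chi<\chi_+,\ \ V\cos\lambda\ge v\}
$$
is a compact, connected subset of the Hill region. It contains $b_{12}$, but not the other collisions or the shape with $Z=0$.

We will need a lower bound for $v_*$ which is accurate for all masses.

\begin{lemma}\label{lemma_euler}
With $k=1+\frac25\kappa$ we have $v_*^2\ge\nu^3(1+kQ)^3$.
\end{lemma}

\begin{proof}
By symmetry assume $\beta\le\alpha$. Take the Euler configuration with body $2$ in the middle, so that $r_1:=r_{13}=R+\beta r$ and $r_2:=r_{23}=R-\alpha r$. Scale it so as to minimize $W=I/2+U$. Then $W=\frac32V^{2/3}$ and
$$
W=\mu mP(r)+\nu\bigl(\alpha P(r_1)+\beta P(r_2)\bigr),
$$
where
$$
P(t)=\frac1t+\frac{t^2}2=\frac32+(t-1)^2\Bigl(\frac12+\frac1t\Bigr).
$$
Varying $r$ with $r_2$ fixed gives $\mu mP'(r)+\nu\alpha P'(r_1)=0$. Since $P'$ is increasing and $r<r_1$, we get $r<1$. Thus $T=\alpha\beta r^2\le1/4$.

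By the Cauchy--Schwarz inequality,
$$
\frac{\alpha(r_1-1)^2}{r_1}+\frac{\beta(r_2-1)^2}{r_2}\ge\frac{T}{\beta r_1+\alpha r_2}\ge\frac TR\ge T-T(R-1).
$$
Also $\alpha(r_1-1)^2+\beta(r_2-1)^2=(R-1)^2+T$. Therefore
$$
\alpha P(r_1)+\beta P(r_2)-\tfrac32\ \ge\ \tfrac32T-\tfrac12T^2\ \ge\ \tfrac{11}8T .
$$
Since $\nu T=\kappa\mu r^2$, this gives
$$
W-\tfrac32\nu\ \ge\ \mu\Bigl(\frac mr+\frac{r^2}{2}\bigl(1+\tfrac74\kappa\bigr)\Bigr)\ \ge\ \tfrac32\,\nu Q\,\bigl(1+\tfrac74\kappa\bigr)^{1/3}.
$$
The cube root is concave in $\kappa$, and it is at least $k$ at $\kappa=0$ and at $\kappa=1$.
\end{proof}

\section{Retrograde Arcs}\label{sec_arcs}

Call a state of any number of bodies a \emph{mirror state} if the bodies lie on a line and their velocities are perpendicular to it. A solution through such a state is invariant under reflection in the line combined with time reversal. If a solution passes through mirror states at times $0$ and $\tau$, and the two lines make an angle $\varphi$, it follows that $q(t+2\tau)=e^{2i\varphi}q(t)$. So the solution is relative periodic \cite{RoyOvenden}. Note that $y=D=0$ at a mirror state of three bodies.

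\begin{definition}
A \emph{retrograde arc} is a collision-free solution on an interval $[0,\tau]$, $\tau>0$, with $h<0$, $c>0$ and $v>v_*$, such that
\begin{enumerate}
\item[(i)] the states at $t=0$ and $t=\tau$ are mirror states;
\item[(ii)] $y>0$ and $D>0$ for $0<t<\tau$;
\item[(iii)] $\chi_-<\chi<\chi_+$ for $0\le t\le\tau$.
\end{enumerate}
\end{definition}

The shape of a retrograde arc moves in $\cR_v$, and its longitude is strictly increasing by (\ref{eq_chi}). We want to show that (ii) survives passage to a limit. The difficulty is a possible double zero of $D$. By (\ref{eq_D}) this can only occur at a balanced shape, that is, where $V_\chi=0$.

\subsection{Locating the balanced shapes}
The next lemma places the relevant balanced shapes near the meridian of $b_{12}$ and bounds the size of the binary. It uses the variable
$$
\xi=\frac{x}{1-w}=-\frac{\tan\chi}{2\sqrt g}.
$$

\begin{lemma}\label{lemma_location}
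Let $v>v_*$, and consider a shape in $\cR_v$ with $\lambda>0$ and $V_\chi=0$. Then
\begin{equation}\label{eq_location}
w<1,\qquad |x|\le\tfrac13y,\qquad |\xi|\le\tfrac38y,
\end{equation}
and
\begin{equation}\label{eq_size}
\frac1\sigma\ge1.8+0.48\,\kappa,\qquad \frac{V^2\cos^2\lambda}{v^2}-1+4w\le\frac{2Q}{3\sigma^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $d=\tan(\lambda/2)\in(0,1)$ and $n=|\tan(\chi/2)|/d$. We claim that $n<1/3$. Suppose not. Exchanging bodies $1$ and $2$ if necessary, we may assume $\chi>0$. Let $\delta=\chi_+-\chi$, and let $\theta_{ij}\in(0,2\pi)$ be congruent to $\chi-\chi_{ij}$. Then $\chi\le\theta_{ij}<2\pi-\delta$ for each pair.

Scale the triangle so that $I=1+d^2$, and put $a_{ij}=\mu_{ij}^{-1/2}\sin(\theta_{ij}/2)$. Then (\ref{eq_distances}) reads
$$
r_{ij}^2=a_{ij}^2+\frac{d^2\cos^2(\theta_{ij}/2)}{\mu_{ij}}=(1-d^2)a_{ij}^2+\frac{d^2}{\mu_{ij}} .
$$
With $p_{ij}=a_{ij}/r_{ij}^3$, the condition $V_\chi=0$ becomes $\sum m_im_j\,p_{ij}\,\partial_\chi a_{ij}=0$. The Euler configuration with longitude $\chi_+$ and $I=1$ has mutual distances
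$$
a^+_{ij}=\mu_{ij}^{-1/2}\sin\frac{\theta_{ij}+\delta}2=a_{ij}\cos\frac\delta2+2\,\partial_\chi a_{ij}\,\sin\frac\delta2 .
$$
Hence $\sum m_im_j\,p_{ij}(a^+_{ij}-a_{ij})\le0$.

Dropping the indices, we check that each pair satisfies
\begin{equation}\label{eq_support}
\frac1{a^+}+p\,(a^+-a)\ge\frac1{r_{ij}}.
\end{equation}
If $\theta\ge\pi$, then $a^+\le a\le r_{ij}$ and $p\le a^{-2}$, so (\ref{eq_support}) follows from $1/a^+\ge1/a+(a-a^+)/a^2$. If $\theta<\pi$, then $\tan(\theta/2)\ge d/3$, so $e=a/r_{ij}$ lies in $[10^{-1/2},1]$. The left side of (\ref{eq_support}) is at least $2\sqrt p-pa=(2\sqrt e-e^2)/r_{ij}$. The concave function $2\sqrt e-e^2$ is at least $1$ at both ends of that interval, which proves (\ref{eq_support}).

Summing (\ref{eq_support}) with weights $m_im_j$ gives $v_*\ge U$. But $V\cos\lambda=U(1-d^2)/\sqrt{1+d^2}\le U$, contrary to $V\cos\lambda\ge v$. So $n<1/3$. From (\ref{eq_sphere}) we find
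$$
1-w=\frac{(1-d^2)(1-d^2n^2)}{1+d^4n^2},\qquad \frac{|x|}y=\frac{n(1-d^2)}{1+d^2n^2},\qquad \frac{|\xi|}{y}=\frac{n(1+d^4n^2)}{1-d^4n^4}\le\frac n{1-n^2},
$$
and (\ref{eq_location}) follows.

For (\ref{eq_size}), scale so that $R=1$. Then
$$
V^2=\nu^3(1+w)\Bigl(\alpha\gamma(-\beta)+\beta\gamma(\alpha)+\frac Q\sigma\Bigr)^2,\qquad \gamma(t)=\frac1{|1-t\zeta|}.
$$
The distance from $1$ to the line $\R\zeta$ is $y/s\ge\sqrt{0.9}$. With $u=\gamma y/s\in(0,1]$ we have
$$
\gamma''=s^2(s/y)^3(2-3u^2)u^3\le s^2/4,
$$
because $(2-3u^2)u^3\le0.203$. Taylor's formula gives
$$
\alpha\gamma(-\beta)+\beta\gamma(\alpha)\le1+\alpha\beta s^2/8\le1+w/8 .
$$
Next, $y^2\ge0.9s^2$ implies $(1+w)^2\cos^2\lambda\le1-1.6w+w^2$. For $0\le w\le1$,
$$
(1-1.6w+w^2)(1+2w)(1+w/8)^2\le(1+0.4w)(1+0.27w)\le1+w .
$$
Thus $V^2\cos^2\lambda\le\nu^3(1+Q/\sigma)^2/(1+2w)$, and lemma~\ref{lemma_euler} gives
$$
1\le\frac{V^2\cos^2\lambda}{v^2}\le\frac{(1+Q/\sigma)^2}{(1+2\sigma^2Q)(1+kQ)^3}.
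$$
In particular $\sigma<1$. Put $J=3k+2\sigma^2$. Comparing coefficients of $Q$ shows that the denominator is at least $(1+JQ/2)^2$. Hence $2/\sigma\ge J$. Together with the tangent line inequality $2\sigma^2\ge\frac32-\frac1{2\sigma}$, this is the first part of (\ref{eq_size}).

For the second part use $\bigl((1+AB)/(1+A)\bigr)^2\le1+A(B^2-1)$, valid for $A\ge0$ and $B\ge1$. Taking $A=JQ/2$ and $B=2/(J\sigma)$ gives
$$
\frac{V^2\cos^2\lambda}{v^2}-1+4w\le Q\Bigl(\frac{2}{J\sigma^2}-\frac J2+4\sigma^2\Bigr).
$$
It remains to note that $8\sigma^2\le3\le J$.
\end{proof}

\subsection{Double zeros of $D$}

\begin{lemma}\label{lemma_key}
Consider a state with $h<0$, $c>0$, $v>v_*$, $\lambda>0$ and $\chi_-<\chi<\chi_+$. If $D=\dot D=0$, then $\ddot D<0$.
\end{lemma}

\begin{proof}
By (\ref{eq_improved}) and (\ref{eq_D}), lemma~\ref{lemma_location} applies. Its bound on $\sigma$ yields
\begin{equation}\label{eq_numbers}
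s\le\sigma\le\tfrac59,\qquad \kappa\sigma^3\le0.085,\qquad (m+3\kappa)\sigma^3\le0.254,\qquad \kappa s\sigma\le0.104 .
\end{equation}
Indeed, the middle two bounds are largest at $\kappa=1$. For the last one, the bound for $\kappa\sigma^6$ is largest at $\kappa=3/4$, so that $(\kappa s\sigma)^3=\kappa^2m\cdot\kappa\sigma^6\le\frac4{27}\cdot\frac34\cdot2.16^{-6}$.

Use $(\xi,s)$ as shape coordinates, so that $x=\xi(1-gs^2)$, and put
$$
A_1=(1+2\beta x+\beta^2s^2)^{-3/2},\quad A_2=(1-2\alpha x+\alpha^2s^2)^{-3/2},\quad A=\alpha A_1+\beta A_2 .
$$
Substituting (\ref{eq_newton}) into $\dot D=\sqrt{\mu\nu}\,(z\cdot\ddot Z-Z\cdot\ddot z)$ gives $\dot D=\sqrt{\mu\nu}\,(1-w)\Gamma/R$, where
$$
\Gamma(\xi,s)=\xi\,(\sigma^{-3}-mA)+\kappa(A_1-A_2)\bigl(1-(\alpha-\beta)\xi\bigr).
$$
We have $\Gamma=0$, and we must show that $\Gamma_\xi\dot\xi+\Gamma_s\dot s<0$.

First we improve the bound on $\xi$. Let $\Lambda_0=(s/y)^5$, and let $\Lambda$ be any number with $\Lambda\ge\Lambda_0(1+|\xi|)$. The two quadratic expressions in $A_1$ and $A_2$ are at least $(y/s)^2$. Hence
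$$
A_j\le\Lambda_0,\qquad A_j^{5/3}\le\Lambda_0,\qquad |A_1-A_2|\le\tfrac32\Lambda_0(2|\xi|+s^2).
$$
So $\Gamma=0$ and (\ref{eq_numbers}) imply
$$
(1-0.254\Lambda)\,|\xi|\le\tfrac32\Lambda\,\kappa\sigma^3s^2 .
$$
By (\ref{eq_location}) we may take $\Lambda=1.58$. This gives $|x|\le|\xi|\le4\kappa\sigma^3s^2\le0.13s\le0.073$. Now we may take $\Lambda=1.13$, as we do from here on, and we obtain
\begin{equation}\label{eq_xi}
|\xi|\le2.4\,\kappa\sigma^3s^2 .
\end{equation}

Next we estimate the derivatives of $\Gamma$. Since
$$
\partial_\xi A_1=-3\beta(1-w)A_1^{5/3},\qquad \partial_\xi A_2=3\alpha(1-w)A_2^{5/3},
$$
we have $|\partial_\xi A|\le\frac34\Lambda_0$ and $|\partial_\xi(A_1-A_2)|\le3\Lambda_0$. Therefore
\begin{equation}\label{eq_Gammaxi}
\sigma^3\Gamma_\xi\ge1-\Lambda(m+3\kappa)\sigma^3-\tfrac32\Lambda\kappa\sigma^3(2|\xi|+s^2)\ge0.64 .
\end{equation}
By (\ref{eq_xi}), $|\partial_sx|=2w|\xi|/s\le0.41s$. So $|\partial_sA_1|\le4.23\,\beta\Lambda_0s$ and $|\partial_sA_2|\le4.23\,\alpha\Lambda_0s$. Since (\ref{eq_xi}) also gives $|\xi|\le0.128\kappa$, we get
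\begin{equation}\label{eq_Gammas}
|\Gamma_s|\le\frac{3|\xi|}{\sigma^3s}+\tfrac12(4.23\Lambda s)|\xi|+4.23\Lambda\kappa s\le(7.2+0.31+4.78)\kappa s\le12.3\,\kappa s .
\end{equation}

Finally we compare the velocities. Since $D=0$, equations (\ref{eq_chi}) and (\ref{eq_sphere}) give
$$
\dot\xi=-\frac{2c}{I}\,\frac{y(1+w)}{(1-w)^2}<0 .
$$
The spherical distance to $b_{12}$ is $2\arctan(\sqrt g\,s)$, so (\ref{eq_speed}) gives
$$
\frac{2\sqrt g\,|\dot s|}{1+w}\le\frac{2c}{I}\Bigl(\frac{V^2}{v^2}-1\Bigr)^{1/2}.
$$
Now $(1-w)^2\le(1-w)/(1+w)\le\cos\lambda$ and $\sin^2\lambda\le4w$. Using (\ref{eq_size}),
$$
\frac{\dot s^2}{\dot\xi^2}\le\frac{\cos^2\lambda}{4gy^2}\Bigl(\frac{V^2}{v^2}-1\Bigr)\le\frac{1}{3.6\,w}\cdot\frac{2Q}{3\sigma^2}\le\Bigl(\frac{0.44}{\sigma^2}\Bigr)^2 .
$$
Combining this with (\ref{eq_Gammaxi}), (\ref{eq_Gammas}) and (\ref{eq_numbers}),
$$
\frac{|\Gamma_s\dot s|}{\Gamma_\xi|\dot\xi|}\le\frac{12.3\cdot0.44}{0.64}\,\kappa s\sigma<0.9 .
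$$
So $\dot\Gamma$ has the sign of $\dot\xi$.
\end{proof}

We can now show that the inequalities defining a retrograde arc are automatically strict.

\begin{lemma}\label{lemma_strict}
Suppose a solution satisfies the definition of a retrograde arc, except that {\rm(ii)} is weakened to $y\ge0$ and $D\ge0$. Then it is a retrograde arc. Moreover $\chi(0)<0<\chi(\tau)$, and the zeros of $y$ and $D$ at $t=0$ and $t=\tau$ are simple.
\end{lemma}

\begin{proof}
By (\ref{eq_D}) and (\ref{eq_signs}), $\dot D\ne0$ whenever $\lambda=0$. So $\dot D(0)>0>\dot D(\tau)$, and this forces $\chi(0)<0<\chi(\tau)$. At an interior zero of $D$ we would have $\dot D=0$ and $\ddot D\ge0$. Then $\lambda>0$, contrary to lemma~\ref{lemma_key}.

Since $U$ is even in $\lambda$, equations (\ref{eq_chi}) and (\ref{eq_lambda}) give
$$
\tfrac{d}{dt}(I\dot\lambda)=-\frac{4cD}{I\cos\lambda}+b(t)\lambda
$$
with $b$ smooth. At an interior zero of $\lambda$ we would get $\dot\lambda=0$ and $\ddot\lambda<0$, which is impossible. If $\dot\lambda(0)=0$, then $\lambda=-\frac23c\dot D(0)I(0)^{-2}t^3+O(t^4)$, which is negative for small $t>0$. The same argument applies at $t=\tau$.
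\end{proof}

\section{Regularization and Compactness}\label{sec_compact}

A sequence of retrograde arcs might approach a collision, become arbitrarily long, or grow without bound. We show that only the last can happen, and only in one way.

\begin{lemma}\label{lemma_compact}
Fix $v_0>v_*$, and consider a sequence of retrograde arcs with $h=-1$, $v\ge v_0$ and $Z(0)>0$. There is a subsequence for which one of the following holds.
\begin{enumerate}
\item[(a)] The arcs converge to a retrograde arc.
\item[(b)] Uniformly along the arcs, $R\to\infty$, $R/R(0)\to1$, $r\to\mu m/2$, and the osculating eccentricities of $z$ and $Z$ tend to $0$. Moreover $\ell>0$ and $L>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the arcs to relative periodic solutions. The letter $C$ denotes positive constants which are the same for all of them. The shapes lie in $\cR_{v_0}$ or its mirror image, so $r\le CR$ and $r_{13},r_{23}\ge R/C$. Hence
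$$
\ddot z=-mf(z)+F,\qquad |F|\le Cr/R^3,\qquad |\ddot Z+f(Z)|\le Cr^2/R^4 .
$$
From $K+1=U\le C/r$ we get $r\le C$, $r|\dot z|^2\le C$ and $|\ell|\le C\sqrt r$. Also
\begin{equation}\label{eq_radial}
|\ddot R-L^2/R^3|\le C/R^2 .
\end{equation}
Let $R_*$ be the maximum of $R$. Where it is attained, $\dot R=0$ and $L^2\le CR_*$.

We use Levi-Civita's variables \cite{LeviCivita}, given by $z=u^2$ and $dt=r\,d\vartheta$. With primes for $d/d\vartheta$,
\begin{equation}\label{eq_LC}
2u''=h_1u+r\bar uF,\qquad 2|u'|^2=m+h_1r .
\end{equation}
Here $h_1=\frac12|\dot z|^2-m/r$. The energy relation expresses $h_1$ as a function of $(u,Z,\dot Z)$ which is smooth at $u=0$.

\medskip
\emph{Case 1: $R_*\to\infty$.} On any bounded time interval around a maximum of $R$ we have $\dot Z\to0$, and hence $h_1\to-1/\mu$. So, along a subsequence, $u$ converges on bounded $\vartheta$-intervals to a nonzero harmonic oscillation. The limit changes sign after half a period. Start from a value of $\vartheta$ where the limit is nonzero. Over the next half period $\arg\zeta$ changes by nearly an odd multiple of $2\pi$, since the direction of $Z$ is nearly constant. But $\arg\zeta$ stays in $[0,\pi]$ along a retrograde arc. Applying this on both sides of the maximum, we see that the arcs have bounded length in $\vartheta$. So $\tau$ is bounded.

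Consequently $R=R_*+o(1)$, $\dot R=O(R_*^{-2})$ and $\dot L=O(R_*^{-3})$ along the whole arc. Since $\ddot R$ vanishes somewhere, $L^2/R\to1$. Thus the eccentricity of $Z$ tends to $0$. Since $c>0$ and $\ell$ is bounded, $L>0$. So $Z$ turns through the angle $\varphi=\tau R_*^{-3/2}(1+o(1))$.

The eccentricity vector $E=i\ell\dot z/m-z/r$ of the binary satisfies
$$|\dot E|\le2r|\dot z||F|/m\le CR_*^{-3}.$$
At both ends of the arc it is a real multiple of $Z$. Therefore $|E(0)|\sin\varphi\le C\tau R_*^{-3}$, and $E\to0$ uniformly. It follows that $r\to\mu m/2$ and $\ell\ne0$. Since $\arg\zeta$ increases by $\pi$ while $\varphi\to0$, we have $\ell>0$. This is (b).

\medskip
\emph{Case 2: $R_*$ is bounded.} Evaluating $c=\nu L-\mu\ell$ at the maximum shows that $c$ is bounded. Also $c\ge v_0/\sqrt2$ and $|\ell|\le C\sqrt R$. By (\ref{eq_radial}) there is $R_0>0$ such that $\ddot R\ge1/(CR^3)$ whenever $R\le R_0$. If the minimum of $R$ tended to $0$, then $R$ would pass $R_0$ with $\dot R\to\infty$. As $\ddot R$ is bounded below for $R\ge R_0$, this would force $R_*\to\infty$. So $R$ is bounded away from $0$. Then $Z$ and $\ddot Z$ are bounded for all time, and so are $\dot Z$ and $h_1$.

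Thus $(u,u',Z,\dot Z)$ stays in a compact set on which the regularized vector field is smooth. Pass to a subsequence along which the initial states converge and the $\vartheta$-lengths tend to some $S\in[0,\infty]$. The collisions of the limit solution are isolated, because $u'\neq0$ where $u=0$. For $0\le\vartheta<S$ its shape lies in $\cR_{v_0}$, its longitude is nondecreasing, and $D\ge0$ away from collisions.

Suppose $S=\infty$. Then $\chi$ is constant on the $\omega$-limit set. By (\ref{eq_chi}), $D=\lambda=0$ at the noncollision points of that set. So $\dot D=0$ there, contrary to (\ref{eq_signs}). Hence $S<\infty$.

Let $\theta=\arg Z$ with $\theta(0)=0$, and put $\hat u=\bar ue^{i\theta/2}$. Then $\hat u^2=R\zeta$, and we may choose the sign of $u$ so that $\hat u$ lies in the closed first quadrant. At the start of each arc $\hat u$ is real and $\hat u'$ is imaginary. At the end $\hat u$ is imaginary and $\hat u'$ is real. These properties pass to the limit. Since $\hat u$ and $\hat u'$ never vanish together, $S>0$. There is no collision for $0<\vartheta<S$, since $\hat u$ would leave the quadrant.

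Suppose there is a collision at $\vartheta=0$. Then $\bar u'(0)=ia$ with $a>0$. By (\ref{eq_LC}), $2\re u''=h_1\re u+O(\vartheta^5)$ with zero initial data, so $\re u=O(\vartheta^7)$. At the collision $\ell=0$, so $\dot\theta=\Omega=c/(\nu R^2)>0$ and $\theta=\frac13\Omega a^2\vartheta^3+o(\vartheta^3)$. Therefore
$$
\re\hat u=-\tfrac16\Omega a^3\vartheta^4+o(\vartheta^4),
$$
and again $\hat u$ leaves the quadrant. A collision at $\vartheta=S$ reduces to this case if we reverse time, reflect the plane and exchange bodies $1$ and $2$.

The limit is therefore collision-free, and lemma~\ref{lemma_strict} gives (a).
\end{proof}

\section{Nearly Circular Arcs}\label{sec_circular}

We will count arcs by the Brouwer degree \cite{Deimling}. It is defined for a continuous map from an open subset of $\R^n$ to $\R^n$ with compact zero set. It is invariant under a homotopy defined on an open subset of $[0,1]\times\R^n$, provided the zero set of the homotopy is compact.

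Let $\Sigma$ be the set of mirror states with $Z=1$ and $z>0$. It has coordinates $(r,\ell,L)$. Let $\Sigma^\circ$ be the open subset where $\dot y(0)>0$ and the solution reaches a first positive zero $\tau$ of $y$, without collision, with $Z(\tau)\ne0$ and $\dot y(\tau)<0$. The zeros of the continuous map
$$
\Phi:\Sigma^\circ\to\R^2,\qquad \Phi=(\dot r(\tau),\dot R(\tau)),
$$
are the initial states of solutions which end at a mirror state. By lemma~\ref{lemma_strict}, every retrograde arc gives such a zero after a rotation and a scaling.

\subsection{Osculating elements}
Consider a perturbed Kepler problem $\ddot Y=-Mf(Y)+F$ with $j=Y\wedge\dot Y>0$ and polar angle $\theta$. Put
$$
\eps=\frac{j^2}{M|Y|}-1-\frac{ij}{M}\frac{d|Y|}{dt},\qquad G=\frac{|Y|^2e^{-i\theta}F}{M}.
$$
Then $\eps e^{i\theta}$ is the eccentricity vector, and $\eps$ is real exactly when the radial velocity vanishes. Differentiation gives
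\begin{equation}\label{eq_gauss}
\begin{gathered}
\frac{d\eps}{d\theta}+i\eps=2\im G-i\re G+\frac{i\,\im\eps\,\im G}{1+\re\eps},\\
\frac{d\log j^2}{d\theta}=\frac{2\im G}{1+\re\eps},\qquad \frac{d\log|Y|}{d\theta}=-\frac{\im\eps}{1+\re\eps}.
\end{gathered}
\end{equation}
When $|\eps|\le1/5$, the right side of the first equation has modulus at most $2.1|G|$. Suppose this bound on $\eps$ holds on $[0,\Theta]$, and that $\eps$ is real at both ends. The distances from $\eps e^{i\theta}$ to the lines $\R$ and $e^{i\Theta}\R$ then add up to at most $2.1\int|G|\,d\theta$. Hence
\begin{equation}\label{eq_twolines}
|\eps|\,|\sin\Theta|\le2.1\int_0^\Theta|G|\,d\theta .
\end{equation}

When $\ell,L>0$ we apply this to $Y=\bar z$, $M=m$ and to $Y=Z$, $M=1$, using subscripts $1$ and $2$ respectively. Put
$$
a=\frac{\ell^2}{m^{4/3}R},\qquad\text{so that}\qquad \sigma=\frac{a}{1+\re\eps_1},\qquad \frac{d\theta_2}{d\theta_1}=\sigma^2\sqrt{\frac{1+\re\eps_2}{a}} .
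$$
With $\psi=\arg\zeta=\theta_1+\theta_2$ as independent variable, (\ref{eq_gauss}) becomes a closed system for $(\eps_1,\eps_2,a)$.

The power series of $f(1-Y)=(1-Y)^{-1/2}(1-\bar Y)^{-3/2}$ has positive coefficients, so it is majorized by $(1-|Y|)^{-2}$. We insert it in (\ref{eq_newton}), where the linear terms cancel in the equation for $Z$. Since $\alpha^n+\beta^n\le1$ for $n\ge1$ and $\alpha\beta^n+\beta\alpha^n\le1/4$ for $n\ge2$, we find
\begin{equation}\label{eq_G}
|G_1|\le\kappa\sigma^3\frac{2-s}{(1-s)^2},\qquad |G_2|\le\frac{s^2(3-2s)}{4(1-s)^2}.
\end{equation}

\subsection{The degree}
The initial values $a_0=a(0)$, $\eps_1(0)$, $\eps_2(0)$ are real coordinates on the part of $\Sigma$ where $\ell,L>0$. Let $\cB\subset\Sigma^\circ$ be the set of these states for which $a_0\le1/5$ and the solution satisfies
\begin{equation}\label{eq_box}
|\eps_1|<\tfrac1{10},\qquad |\eps_2|<\tfrac15,\qquad |\log(a/a_0)|<\log\tfrac65\qquad\text{for }0\le\psi\le\pi .
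\end{equation}

\begin{lemma}\label{lemma_degree}
Let $a_0$ range over a compact interval in which $0<a_0\le1/5$ and $\kappa a_0^{3/2}\le1/120$. Then the corresponding zeros of $\Phi$ in $\cB$ form a compact set, and $\Phi$ has degree $\pm1$ on each slice $a_0=\mathrm{const}$ of $\cB$. As $a_0\to0$, these zeros give retrograde arcs, with $c\to\nu$ and $v\to\infty$.
\end{lemma}

\begin{proof}
On $\cB$ the components of $\Phi$ are negative multiples of $\im\eps_1(\pi)$ and $\im\eps_2(\pi)$. Deform the system by multiplying $G_1$ and $G_2$ by a parameter in $[0,1]$. Consider a solution of a deformed system which satisfies (\ref{eq_box}) with weak inequalities, and for which $\eps_1$ and $\eps_2$ are real at $\psi=0$ and $\psi=\pi$. We show that the inequalities are strict.

We have $s\le\sigma\le\frac43a_0\le\frac4{15}$ and $d\theta_2/d\theta_1\le\sigma^{3/2}\sqrt{4/3}\le0.16$. So $\theta_2$ increases by an angle $\varphi\in(0,0.44)$, $\theta_1$ increases by $\pi-\varphi$, and $\varphi/\sin\varphi\le1.04$. By (\ref{eq_G}),
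$$
|G_2|\le0.082,\qquad |G_1|\frac{d\theta_1}{d\theta_2}\le\frac{390}{121}\,\kappa\sigma\sqrt{\frac{a}{0.8}}\le5.27\,\kappa a_0^{3/2}\le0.044 .
$$
Now (\ref{eq_twolines}) gives $|\eps_1|\le0.097$ and $|\eps_2|\le0.18$. From (\ref{eq_gauss}),
$$
|\log(a/a_0)|\le\Bigl(\frac{2\cdot0.044}{0.9}+\frac14\Bigr)\varphi<0.16<\log\tfrac65 .
$$
So the zero set of the homotopy is compact. When $G_1=G_2=0$ we have $\im\eps_j(\pi)=-\eps_j(0)\sin\varphi$ for $j=1,2$. This map has degree $1$.

As $a_0\to0$, the same estimates show that $\eps_1,\eps_2\to0$, $a/a_0\to1$ and $R\to1$ uniformly. Hence $h\to-\infty$, $c\to\nu$ and $\chi\to0$. The leading term of $\dot D$ is $\sqrt{\mu\nu}\,mr^{-2}\cos\psi$, and that of $\dot\psi$ is $\sqrt{m/r^3}$. So a positive constant multiple of $D$ tends to $\sin\psi$ in $C^1[0,\pi]$. Since $D$ vanishes at both ends, it is positive in between.
\end{proof}

\section{Periodic Orbits on the Integral Manifolds}

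The results of the last three sections combine to give the analogue of Birkhoff's theorem.

\begin{theorem}\label{th_retrograde}
Let the three masses be arbitrary. If $h<0$, $c>0$ and $c\sqrt{2|h|}>v_*$, then there is a retrograde arc with energy $h$ and angular momentum $c$. It extends to a collision-free relative periodic solution whose shape describes a simple closed curve around $b_{12}$, symmetric about the equator.
\end{theorem}

\begin{proof}
By scaling it is enough to find a retrograde arc with a given value $v=v_0>v_*$. Suppose there is none. Let $\cS\subset\Phi^{-1}(0)$ be the set of initial states of retrograde arcs with $v>v_0$, or equivalently with $v\ge v_0$. The zeros of $y$ and $D$ at the ends of an arc are simple, so $\cS$ is open in $\Phi^{-1}(0)$. Choose an open set $O\subset\Sigma^\circ$ with $O\cap\Phi^{-1}(0)=\cS$.

The function $\hat a=\max(a,\sigma/2)$ is positive and continuous on $\Sigma$, and it equals $a_0$ on $\cB$. By lemma~\ref{lemma_compact}, any sequence in $\cS$ has a subsequence which either converges in $\cS$, or lies in $\cB$ and has $\hat a\to0$. So $\cS\cap\{\hat a\ge\delta\}$ is compact for every $\delta>0$. It follows that the degree of
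$$
(\Phi,\ \hat a-\delta):O\to\R^3
$$
is defined and independent of $\delta>0$. For large $\delta$ there are no zeros, and the degree is $0$.

For small $\delta$, the same alternative shows that $\cS\cap\{\hat a=\delta\}$ lies in $\cB$. Conversely, by lemma~\ref{lemma_degree}, every zero of $\Phi$ in $\cB$ with $a_0=\delta$ belongs to $\cS$. So the degree is $\pm1$, a contradiction.

Along the arc the shape passes through the upper hemisphere, with strictly increasing longitude, from one side of $b_{12}$ to the other. Its mirror image closes up the curve.
\end{proof}

\begin{theorem}\label{th_components}
For any three positive masses, any $h<0$ and any $c\ne0$, every connected component of $\cM(h,c)$ contains a collision-free relative periodic solution.
\end{theorem}

\begin{proof}
By time reversal assume $c>0$. Completing the square in (\ref{eq_kinetic}), the energy relation becomes
$$
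\frac{\dot I^2}{4}+2|h|\Bigl(\sqrt I-\frac V{2|h|}\Bigr)^2+\frac{I^2}4\bigl(\dot\lambda^2+\dot\chi^2\cos^2\lambda\bigr)=\frac{V^2-v^2}{2|h|}.
$$
So $\cM(h,c)$ projects properly onto the Hill region with the collisions deleted. Modulo rotations each fiber is a three-sphere or a point. The collisions are interior points of $\{V\ge v\}$. Hence the components of $\cM(h,c)$ correspond to those of $\{V\ge v\}$.

By (\ref{eq_distances}), $V$ is a convex function of the projection of the shape to the equatorial disk. So from any shape we can reach the equator, and then a collision, without decreasing $V$. Thus a given component contains a collision, which we may label $b_{12}$.

If $v>v_*$, the solution of theorem~\ref{th_retrograde} meets $\cR_v$, and so it lies over this component. If $v\le v_*$, the component contains the equatorial arc from $b_{12}$ to an Euler shape with $V=v_*$. The homographic solution with that shape, energy $h$ and eccentricity $\sqrt{1-v^2/v_*^2}<1$ has angular momentum $c$. It is periodic and collision-free.
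\end{proof}

\begin{remark}
Planar solutions are also spatial ones. So every integral manifold of the spatial three-body problem with negative energy and nonzero angular momentum contains a collision-free relative periodic solution.
\end{remark}

\section{Adding More Bodies}

Suppose that $N$ bodies can be divided into three nonempty groups whose total masses satisfy
\begin{equation}\label{eq_masses}
\frac{M_1M_2}{M_1+M_2}\ge\frac52M_3 .
\end{equation}
This is always possible when $N\ge11$. Let the third group consist of a lightest body, and put at least five bodies in each of the other two.

Starting with three bodies of masses $M_1,M_2,M_3$, we reach the given system by splitting one body at a time into two. At the stage with $n$ bodies, let $z,Z$ be the Jacobi vectors of the centers of mass of the three groups. Let $Y_j$ be the vector joining the centers of mass of the two parts created by the $j$th splitting. Then $z,Z,Y_1,\dots,Y_{n-3}$ are coordinates on configuration space.

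Let $\Sigma_n$ be the space of mirror states with $Z=1$ and $z>0$. It has dimension $2n-3$. Define $\Sigma_n^\circ$ and $\tau$ as in section~\ref{sec_circular}, requiring also that $z(\tau)\ne0$ and that $Z$ turn through an angle $\varphi\in(0,\pi)$ during $[0,\tau]$. Define $\Psi_n:\Sigma_n^\circ\to\R^{2n-3}$ by
$$
\Psi_n=\Bigl(\dot r(\tau),\ \dot R(\tau),\ c,\ \bigl(\im(e^{-i\varphi}Y_j(\tau)),\ \re(e^{-i\varphi}\dot Y_j(\tau))\bigr)_{1\le j\le n-3}\Bigr).
$$
The components other than $c$ vanish exactly when the final state is a mirror state.

\begin{lemma}\label{lemma_split}
Assume (\ref{eq_masses}). For $3\le n\le N$ there is an open set $O_n$, with compact closure in $\Sigma_n^\circ$, such that $\Psi_n$ has no zeros on $\partial O_n$ and has nonzero degree on $O_n$.
\end{lemma}

\begin{proof}
Let $n=3$. Condition (\ref{eq_masses}) says that $\mu\ge\frac52\kappa$. Since $m\ge4\mu$, we get $\kappa\le1/11$. So lemma~\ref{lemma_degree} applies for all $a_0\le1/5$. At the zeros of $\Phi$ in $\cB$ we have $c>0$ when $a_0=\delta$ is small. When $a_0=1/5$,
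$$
c=\kappa m\sqrt{1+\eps_2(0)}-\frac{\mu m^{2/3}}{\sqrt5}\le\kappa m^{2/3}\Bigl(\sqrt{\tfrac65}-\sqrt{\tfrac54}\Bigr)<0 .
$$
On $\cB\cap\{\delta<a_0<1/5\}$, the linear homotopy from $\Psi_3=(\Phi,c)$ to $(\Phi,\frac1{10}-a_0)$ therefore has compact zero set. So $\Psi_3$ has degree $\pm1$ there. Take for $O_3$ a small neighborhood of its zeros.

Now suppose $O_n$ has been found, and split one body into a binary with relative vector $Y$. Let $X\in\overline{O}_n$, let $(e,b)$ lie in a small closed disk $\Delta$ about the origin of $\R^2$, and let $p$ be a large integer. Start the old coordinates at $X$. Start $Y$ on the positive real axis, moving counterclockwise, with $\eps=e$ and with Keplerian mean motion
$$
\frac{2\pi p+\varphi(X)+b}{\tau(X)} .
$$
This embeds $\overline O_n\times\Delta$ in $\Sigma_{n+1}$.

We estimate the solution on a time interval slightly longer than $[0,\tau(X)]$, uniformly in $(X,e,b)$. The estimates hold as long as the binary has eccentricity at most $1/5$, its semimajor axis stays within a factor $2$ of the initial value, and the old coordinates stay near their $n$-body solution. For large $p$ they show that these conditions never fail.

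We have $|Y|=O(p^{-2/3})$ and $|\dot Y|=O(p^{1/3})$. The equations for the old coordinates are perturbed by $O(|Y|^2)$, since the linear terms cancel. So these coordinates, their velocities, $\tau$ and $\varphi$ all change by $O(p^{-4/3})$. The total angular momentum changes by $O(p^{-1/3})$.

The perturbing force on the binary is $F=T(t)Y+O(|Y|^2)$, where $T$ is a symmetric matrix which is bounded together with $\dot T$. Thus $G=O(p^{-2})$, and by (\ref{eq_gauss}) the eccentricity vector changes by $O(p^{-1})$. An integration by parts shows that the Kepler energy changes by
$$
\int F\cdot\dot Y\,dt=O(|Y|^2)+O(|Y|^2|\dot Y|)=O(p^{-1}).
$$
This energy has size $p^{2/3}$, so the mean motion changes by $O(p^{-2/3})$. The mean longitude is a smooth, scale-invariant, circle-valued function of the Kepler state. Its derivative therefore differs from the mean motion by $O(p|G|)=O(p^{-1})$. At the perturbed final time it equals $2\pi p+\varphi(X)+b+o(1)$.

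Multiply the last two components of $\Psi_{n+1}$ by the positive factors which normalize the initial semimajor axis and mean motion to $1$. As $p\to\infty$, the resulting map converges uniformly to
$$
\bigl(\Psi_n(X),\ H(\varphi(X),e,b)\bigr).
$$
Here $H=\bigl(\im(e^{-i\varphi}Y),\re(e^{-i\varphi}\dot Y)\bigr)$ is evaluated on the normalized Kepler ellipse with eccentricity vector $e$, at mean longitude $\varphi+b$. To first order in $(e,b)$,
$$
H=(b+2e\sin\varphi,\ -b-e\sin\varphi).
$$
The determinant is $-\sin\varphi$, which is bounded away from zero on $\overline O_n$. If $\Delta$ is small enough, the limit map therefore has no zeros on the boundary of $\overline O_n\times\Delta$, and its degree is that of $\Psi_n$ up to sign. For any large $p$ we may take $O_{n+1}$ to be the image of $O_n\times\operatorname{int}\Delta$.
\end{proof}

The case $n=3$ gives a collision-free relative periodic solution with $c=0$ for any three masses satisfying (\ref{eq_masses}). With at least one splitting we get every angular momentum.

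\begin{theorem}\label{th_N}
Let $N\ge11$ and let the masses be arbitrary, or more generally let $N\ge4$ and assume (\ref{eq_masses}). For every $h<0$ and every $c\in\R$, the planar $N$-body problem has infinitely many collision-free relative periodic solutions with energy $h$ and angular momentum $c$, distinct modulo rotation and time translation.
\end{theorem}

\begin{proof}
Let $\omega$ be the desired value of the scale-invariant quantity $c\sqrt{|h|}$. Consider the last splitting in the proof of lemma~\ref{lemma_split}. As $p\to\infty$, the energy of the initial states tends uniformly to $-\infty$. So we may replace the component $c$ of $\Psi_N$ by $c-\omega/\sqrt{|h|}$ without changing the limit map. For every large $p$ the modified map has a zero. This gives a collision-free relative periodic solution with $c\sqrt{|h|}=\omega$, and a scaling gives it the required integrals. The maximum of $|Y_{N-3}|/R$ along the solution is positive and tends to $0$ as $p\to\infty$. So infinitely many of these solutions are distinct.
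\end{proof}

\begin{remark}
When no grouping satisfies (\ref{eq_masses}), we have not proved existence on every integral manifold for $4\le N\le10$, or for three bodies with $c=0$. That condition was used only to find $O_3$, a set of collision-free three-body arcs on which the zero angular momentum problem has nonzero degree.
\end{remark}

\end{document}
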